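\documentclass[a4paper,10pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\bDelta}{\boldsymbol{\Delta}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\ncRCD}{ncRCD}
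\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Weyl's law with sharp remainder for non collapsed $\RCD$ metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Weyl's law holds with the optimal remainder $O(\lambda^{n-1})$ on every compact non collapsed $\RCD(K,n)$ space without boundary. The constant depends only on $n$, $K$ and bounds for the diameter and the volume, which is new also for smooth closed manifolds. The proof is built on the volume bound for the quantitative singular strata. As a consequence we obtain the same remainder for the Dirichlet and Neumann Laplacians of an arbitrary bounded convex domain.
\end{abstract}

\tableofcontents

\section*{Introduction}

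Let $0=\lambda_0^2<\lambda_1^2\le\dots$ be the eigenvalues of the Laplacian of a closed $n$-dimensional Riemannian manifold $M$, and let $N(\lambda)$ be the number of indices $j$ with $\lambda_j\le\lambda$. The sharp form of Weyl's law, due to Levitan, Avakumovi\'c and H\"ormander \cite{Lev,Ava,Hor}, states that
\begin{equation}\label{eq:weyl}
N(\lambda)=c_n\operatorname{vol}(M)\lambda^n+O(\lambda^{n-1}),\qquad c_n\doteq\frac{\omega_n}{(2\pi)^n},
\end{equation}
where $\omega_n$ is the volume of the Euclidean unit ball. The round sphere shows that the exponent $n-1$ cannot be lowered. The classical proofs use a parametrix, so the implied constant depends on the injectivity radius and on several derivatives of the metric. The smoothness was later reduced, down to a modulus of continuity for the first derivatives of the coefficients \cite{Zie,Ivr,BI}. For Euclidean domains, \eqref{eq:weyl} holds when the boundary is smooth \cite{See}, while the general bounds for Lipschitz and for convex domains carry an extra factor $\log\lambda$ (see \cite{Cou,NS,FL}).

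A lower bound on the Ricci curvature determines the order of growth of $N(\lambda)$ \cite{Cheng,LY}. On non collapsed Ricci limit spaces, and more generally on non collapsed $\RCD(K,n)$ spaces ($\ncRCD(K,n)$ for short, see \cite{DPG}), the leading term of \eqref{eq:weyl} is correct as well \cite{Ding,AHT,ZZ}. It can fail for collapsed limits \cite{DHPW}. These results are proved by blow-up and give no rate. This leaves open whether the sharp remainder survives under a lower Ricci bound alone. The known methods do not apply, since the singular set can be dense and the metric need not be continuous in any chart.

The singular set can nevertheless be controlled scale by scale. Cheeger and Naber \cite{CN} combined quantitative differentiation with cone splitting to bound the volume of the effective singular strata of non collapsed Ricci limits. Antonelli, Bru\`e and Semola \cite{ABS} extended the argument to $\ncRCD$ spaces. In the absence of boundary, their estimate says that the centres of the balls of radius $r$ which are far from Euclidean fill a volume of order at most $r^{2-\eta}$.

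Our purpose is to use this idea to answer the question above. Theorem~\ref{thm:main} proves \eqref{eq:weyl} on every compact $\ncRCD(K,n)$ space without boundary, with a constant depending only on $n$, $K$, the diameter and the volume. We are not aware of any earlier power saving in this generality. Corollary~\ref{cor:convex} removes the logarithm for all convex domains.

Let us explain the link between the two subjects. An almost Euclidean ball of radius $r$ should contribute an error of order $(\lambda r)^{n-1}$ to $N(\lambda)$. One therefore needs a covering by such balls with $\sum r_a^{n-1}$ bounded. Quantitative stratification gives one with $\sum r_a^{n-3/2}$ bounded, so the loss $\eta$ is harmless. Three further steps replace the parametrix.
\begin{enumerate}
\item We add to the Laplacian an absorbing potential that dominates the Hessians of the harmonic charts of the covering. For the damped operator, a multiplier argument gives a pointwise resolvent bound, whatever the behaviour of the geodesics.
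\item The damping changes the resolvent by an amount that is controlled in trace norm by the integral of the potential.
\item Around each point we construct an approximate generator of dilations, with mean error $r^{3/2}$ at scale $r$. It yields a differential equation for the trace of the resolvent, which we integrate up to distance $1/\lambda$ from the spectrum.
\end{enumerate}
The multipliers are those of Morawetz, in the spirit of \cite{PV}. We also use the classical arguments of Birman--Schwinger and Combes--Thomas, and Pleijel's Tauberian formula \cite{Ple}. The stopping time argument for splitting maps goes back to Cheeger and Colding (see \cite{BPS,BNS}). The quadratic correction of harmonic coordinates in the third step is borrowed from Bru\`e, Mondino and Semola \cite{BMS}, who used it to study the average volume of small balls.

Section~\ref{sec:prel} collects the results on $\ncRCD$ spaces that we need. Section~\ref{sec:main} contains the main theorem, its consequences and the proofs.

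\section{Preliminaries}\label{sec:prel}

In the whole paper $n\ge2$ and $(X,\dist,\meas)$ is a compact $\ncRCD(K,n)$ space, that is, an $\RCD(K,n)$ space with $\meas=\mathcal H^n$. We assume that
\begin{equation}\label{eq:class}
\diam X\le D,\qquad \meas(X)\ge v>0,\qquad \partial X=\emptyset .
\end{equation}
The last condition means that there is no point of $\mathcal S^{n-1}\setminus\mathcal S^{n-2}$. In other words, every point with a tangent cone splitting off $\R^{n-1}$ is regular. After a fixed dilation we may and do take $K=-1$. The letters $c,C$ denote positive constants depending only on $n,K,D,v$.

Integrals are taken with respect to $\meas$. We write $f_B=\fint_Bf$ and $\dist_x=\dist(x,\cdot)$. For complex valued functions, $\nabla f\cdot\nabla g$ is bilinear. A reader interested only in manifolds may assume that $X$ is smooth.

\subsection{Calculus and heat flow}

The following facts hold with the same constants on every dilated space $X_\lambda\doteq(X,\lambda\dist,\lambda^n\meas)$, $\lambda\ge1$.

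By the Bishop--Gromov inequality and \cite{DPG}, $\meas(B_r(x))\le Cr^n$ for all $r$ and $\meas(B_r(x))\ge cr^n$ for $r\le\lambda$. The measure is doubling, and the $(1,1)$ and $(2,2)$ Poincar\'e inequalities hold on balls \cite{Raj}. There are cut-off functions with scale invariant bounds on the gradient and on the Laplacian \cite{MN}.

We set $H\doteq-\Delta$ and $P_t\doteq e^{-tH}$, and we denote by $p_t$ the heat kernel. For $0<t\le1$ we have, by \cite{JLZ} and the spectral theorem,
\begin{equation}\label{eq:heat}
p_t+\sqrt t\,|\nabla p_t|\le Cq_t,\qquad |\Delta p_t|\le Ct^{-n/2-1},\qquad q_t(x,y)\doteq t^{-n/2}e^{-\dist(x,y)^2/Ct}.
\end{equation}
Moreover $\|\nabla P_tf\|_\infty\le C\|\nabla f\|_\infty$. The heat trace $Z(t)\doteq\tr P_t$ satisfies \cite{AHT,ZZ}
\begin{equation}\label{eq:leading}
\lim_{t\to0}(4\pi t)^{n/2}Z(t)=\meas(X).
\end{equation}

We use the second order calculus of \cite{Gig}. Every $f\in D(\Delta)$ has a Hessian, and $\|\Hess f\|_2\le C(\|\Delta f\|_2+\|\nabla f\|_2)$. Since $X$ is non collapsed, the tangent module has dimension $n$ and $\tr\Hess f=\Delta f$ \cite{Han,DPG}. If $u$ is harmonic on a ball, then $|\nabla u|^2$ has a measure valued Laplacian there, and
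\begin{equation}\label{eq:bochner}
\bDelta|\nabla u|^2\ge2\left(|\Hess u|^2-|\nabla u|^2\right)\meas .
\end{equation}
If $\psi\in D(\Delta)$ and $|\Delta\psi|\le5|\psi|+\phi$ with $\phi$ bounded, then Moser iteration and the gradient estimate of \cite{Jia} show that $\psi$ is Lipschitz and that
\begin{equation}\label{eq:local}
|\psi|^2(y)+|\nabla\psi|^2(y)\le C\int_{B_1(y)}|\psi|^2+C\sup_{B_1(y)}\phi^2\qquad\text{for a.e. }y.
\end{equation}

Let $\mathscr V$ be the space of vector fields $b=\sum_ia_i\nabla u_i$, where the sum is finite and each $a_i$ is real, Lipschitz and compactly supported in a ball on which $u_i$ is harmonic. Then $\nabla b\in L^2$ and $\dv b=\tr\nabla b\in L^\infty$. For Lipschitz $f,g\in D(\Delta)$, the product rule and an integration by parts give Rellich's identity
\begin{equation}\label{eq:rellich}
-\int\left(\Delta f\,b\cdot\nabla g+\Delta g\,b\cdot\nabla f\right)=\int\left(2\nabla^sb(\nabla f,\nabla g)-\dv b\,\nabla f\cdot\nabla g\right),
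\end{equation}
where $\nabla^sb$ is the symmetric part of $\nabla b$. In particular, if $|\nabla b-\Id|\le E$, then $|\dv b-n|\le CE$ and
\begin{equation}\label{eq:rellich2}
\int\left(\Delta f\,b\cdot\nabla g+\Delta g\,b\cdot\nabla f\right)=(n-2)\int\nabla f\cdot\nabla g+O\left(\int E|\nabla f||\nabla g|\right).
\end{equation}

\subsection{Splitting maps}

For a map $u$ with values in $\R^n$ we denote by $G=(\nabla u_i\cdot\nabla u_j)_{ij}$ its Gram matrix. Since the tangent module has dimension $n$, the tensor $\sum_i\mathrm du_i\otimes\mathrm du_i$ has the same eigenvalues as $G$.

\begin{definition}
A harmonic map $u:B_s(p)\to\R^n$ is \emph{$\delta$-splitting} if $|\nabla u|\le C(n)$ and
\[
\fint_{B_s(p)}|G-I|\le\delta,\qquad s^2\fint_{B_s(p)}|\Hess u|^2\le\delta .
\]
The ball $B_s(p)$ is \emph{$\eps$-Euclidean} if $s\le\eps^2$ and $\meas(B_{s/\eps}(p))\ge(1-\eps)\omega_n(s/\eps)^n$.
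\end{definition}

\begin{theorem}[\cite{DPG,BPS,BNS}]\label{thm:split}
Let $B_s(p)$ be $\eps$-Euclidean.
\begin{enumerate}
\item[(i)] If $\eps\le\eps(n,\delta)$, there exists a $\delta$-splitting map $u:B_s(p)\to\R^n$.
\item[(ii)] If $\eps$ and $\delta$ are smaller than a dimensional constant, every $\delta$-splitting map on $B_s(p)$ satisfies $|u(y)-u(p)|\ge s/4$ whenever $\dist(p,y)=s/2$.
\end{enumerate}
\end{theorem}

Part (ii) follows by compactness. Indeed, a limit of such maps is a harmonic map with $G=I$ on a Euclidean ball \cite{AH}, hence an isometry.

\subsection{Quantitative singular strata}

The stratum $\mathcal S^k_{\eta,r}$ consists of the points $x$ such that, for every $s\in[r,1]$, the ball $B_s(x)$ has Gromov--Hausdorff distance at least $\eta s$ from every ball of radius $s$ centred at the tip of a cone $\R^{k+1}\times C(Y)$.

\begin{theorem}[{\cite[Theorem 2.4]{ABS}}]\label{thm:ABS}
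Let $1\le k<n$ and $\eta,v'>0$. In an $\ncRCD(K,n)$ space whose unit balls have volume at least $v'$,
\[
\mathcal H^n\left(\mathcal S^k_{\eta,r}\cap B_{1/2}(x)\right)\le C(K,n,v',\eta)\,r^{n-k-\eta}\qquad\text{for all $x$ and all }0<r<1/2.
\]
\end{theorem}

We will use it in the following form.

\begin{proposition}\label{prop:deficit}
Let $\mathcal N_{\eps,r}\doteq\{x:\meas(B_r(x))<(1-\eps)\omega_nr^n\}$. Then $\meas(\mathcal N_{\eps,r})\le C_\eps r^{7/4}$ for all $\eps>0$ and $0<r\le1$.
\end{proposition}

\begin{proof}
Let $n\ge3$. We claim that there is $\eta\in(0,1/4]$, depending on $\eps$ and on the data, such that $\mathcal N_{\eps,r}\subset\mathcal S^{n-2}_{\eta,r}$ in the dilated space $X_{1/\eta}$, for all $r<1/2$. Theorem~\ref{thm:ABS} then gives the statement.

If the claim fails, there are $\eta_i\to0$, spaces satisfying \eqref{eq:class}, points $x_i\in\mathcal N_{\eps,r_i}$ of the dilated spaces and radii $s_i\in[r_i,1]$ such that $B_{s_i}(x_i)$ is $\eta_is_i$-close to the ball at the tip of a cone splitting off $\R^{n-1}$. Rescale $s_i$ to $1$. A subsequence converges to an $\ncRCD(0,n)$ space, which has no boundary by \cite[Theorem 1.6]{BNS}. Its unit ball is the ball at the tip of a cone splitting off $\R^{n-1}$. The tip is therefore a regular point and the cone is $\R^n$. By volume convergence \cite{DPG} we get $\meas(B_{s_i}(x_i))/\omega_ns_i^n\to1$. By Bishop--Gromov the same holds at the radii $r_i$, a contradiction.

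If $n=2$ we apply the case already proved to $X\times S^1$. For small $r$, Bishop--Gromov shows that $\mathcal N_{\eps,r}\times S^1$ is contained in the set $\mathcal N_{c\eps,2r}$ of the product.
\end{proof}

\section{The sharp remainder in Weyl's law}\label{sec:main}

\subsection{Statement and first consequences}

We denote by $\lambda_j^2$, $j\ge0$, the eigenvalues of $H$ and by $N(\lambda)$ the number of $j$ with $\lambda_j\le\lambda$.

\begin{theorem}\label{thm:main}
Given $n\ge2$, $K\in\R$ and $D,v>0$, there exists $C=C(n,K,D,v)$ such that the following holds. If $(X,\dist,\mathcal H^n)$ is an $\ncRCD(K,n)$ space without boundary, with $\diam X\le D$ and $\mathcal H^n(X)\ge v$, then
\begin{equation}\label{eq:main}
\left|N(\lambda)-\frac{\omega_n}{(2\pi)^n}\mathcal H^n(X)\lambda^n\right|\le C\lambda^{n-1}\qquad\text{for all }\lambda\ge1.
\end{equation}
\end{theorem}

The theorem applies to closed manifolds with $\operatorname{Ric}\ge K$ and to their non collapsed limits. It also applies to compact Alexandrov spaces without boundary \cite{Pet}, for instance to the boundary of any convex body in $\R^{n+1}$.

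\begin{corollary}
Under the same assumptions, $|\lambda_j-(j/c_n\mathcal H^n(X))^{1/n}|\le C$ for every $j$. In particular $\lambda_{j+1}-\lambda_j\le C$. For $\lambda\ge1$, at most $C\lambda^{n-1}$ of the $\lambda_j$ lie in $[\lambda,\lambda+1]$.
\end{corollary}

\begin{proof}
If $\lambda_j\le2$, then $j\le N(2)\le C$. Otherwise we apply \eqref{eq:main} at $\lambda_j$ and just below it, getting $|j-c_n\mathcal H^n(X)\lambda_j^n|\le C\lambda_j^{n-1}$, and take $n$-th roots. The last assertion follows by subtracting two instances of \eqref{eq:main}.
\end{proof}

\begin{corollary}\label{cor:convex}
Let $\Omega\subset\R^n$ be open and convex, with $\diam\Omega\le D$ and $|\Omega|\ge v$. The counting functions $N^{\rm Dir}$ and $N^{\rm Neu}$ of its Dirichlet and Neumann Laplacians satisfy
\[
\left|N^{\rm Dir}(\lambda)-c_n|\Omega|\lambda^n\right|+\left|N^{\rm Neu}(\lambda)-c_n|\Omega|\lambda^n\right|\le C(n,D,v)\lambda^{n-1}\qquad\text{for all }\lambda\ge1.
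\]
\end{corollary}

The proof is given in Subsection~\ref{sub:convex}.

\begin{remark}
We do not treat general $\ncRCD$ spaces with boundary. The constant in \eqref{eq:main} is not explicit, because the results of Section~\ref{sec:prel} rely on compactness arguments.
\end{remark}

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection{Construction of the covering}

\begin{lemma}[Covering lemma]\label{lem:cover}
For every small $\delta>0$ there are countably many balls $B_a=B_{r_a}(p_a)$, with $r_a\le1/10$, and $\delta$-splitting maps $u_a:10B_a\to\R^n$ such that
\begin{equation}\label{eq:pack}
\sum_ar_a^{n-3/2}\le C_\delta
\end{equation}
and almost every $x\in X$ is \emph{good} for some index $a$. By this we mean that $x\in B_a$ and that, with $C$ independent of $\delta$,
\begin{align}
\fint_{B_s(x)}|G_a-I|+s\fint_{B_s(x)}|\Hess u_a|&\le C\delta^{1/4}&&\text{for }0<s\le4r_a,\label{eq:good1}\\
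|u_a(y)-u_a(x)|&\ge\tfrac12\dist(x,y)&&\text{for }y\in B_{2r_a}(x).\label{eq:good2}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Step 1.} We choose a first generation of balls. Let $\eps$ be so small that both parts of Theorem~\ref{thm:split} apply. By Bishop--Gromov there is a small $\eps_1>0$ with the following property. If $s\le\eps_1$ and $p\notin\mathcal N_{\eps_1,s}$, then every ball with centre in $B_{10\eps_1^2s}(p)$ and radius at most $10\eps_1^2s$ is $\eps$-Euclidean.

Put $s_k=2^{-k}\eps_1$. Let $Y_k$ be the set of points $p$ for which $k$ is the first index with $p\notin\mathcal N_{\eps_1,s_k}$. By Proposition~\ref{prop:deficit} these sets cover almost all of $X$. For $k\ge1$, the $\eps_1^2s_k$-neighbourhood of $Y_k$ is contained in $\mathcal N_{\eps_1/2,s}$ with $s=(2-\eps_1^2)s_k$. Hence, for every $k\ge0$, the set $Y_k$ is covered by at most $C_\delta s_k^{7/4-n}$ balls of radius $\eps_1^2s_k$ centred in $Y_k$. These balls form the first generation. They satisfy \eqref{eq:pack} because $\sum_ks_k^{1/4}\le C$.

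\textbf{Step 2.} Let $B_a$ be a ball already chosen, with $10B_a$ $\eps$-Euclidean, and let $u_a$ be given by Theorem~\ref{thm:split}. Consider the condition
\begin{equation}\label{eq:stop}
s^2\fint_{B_s(x)}|\Hess u_a|^2\le\delta^{1/2}(s/r_a)^{1/4}\qquad\text{for all }0<s\le4r_a.
\end{equation}
By Vitali's lemma, the points of $B_a$ violating \eqref{eq:stop} are covered by balls $B_{5s_j}(x_j)$, where $x_j\in B_a$, the balls $B_{s_j}(x_j)$ are disjoint, and \eqref{eq:stop} fails at $(x_j,s_j)$. Therefore
\[
\sum_js_j^{n-7/4}\le C\delta^{-1/2}r_a^{1/4}\int_{10B_a}|\Hess u_a|^2\le C\delta^{1/2}r_a^{n-7/4}.
\]
For small $\delta$ this gives $5s_j\le r_a/2$ and $\sum_j(5s_j)^{n-3/2}\le\frac12r_a^{n-3/2}$. We add the balls $B_{5s_j}(x_j)$ to the next generation and iterate.

All descendants of a first generation ball $B$ are contained in $2B$. By Step 1, all the balls to which we apply Theorem~\ref{thm:split} are thus $\eps$-Euclidean. Summing over the generations gives \eqref{eq:pack}. Almost no point belongs to infinitely many $B_a$, so almost every $x$ lies in some $B_a$ and satisfies \eqref{eq:stop} there.

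At such a point the Poincar\'e inequality gives $\fint_{B_s(x)}|G_a-(G_a)_{B_s(x)}|\le C\delta^{1/4}(s/r_a)^{1/8}$. Summing over dyadic radii we get \eqref{eq:good1}. In particular $u_a$ is $C\delta^{1/4}$-splitting on each $B_s(x)$, and Theorem~\ref{thm:split}(ii) gives \eqref{eq:good2}.
\end{proof}

From now on $\delta$ is fixed, depending only on the data. It must be small enough for the proofs of Proposition~\ref{prop:euler} and Lemma~\ref{lem:morawetz}, where the constants multiplying $\delta^{1/4}$ do not depend on $\delta$.

\subsubsection{Approximate dilations}

In $\R^n$ the vector field $b(y)=y-x$ satisfies $\nabla b=\Id$. We now construct a substitute for it. It is important that the error is bounded by a function that does not depend on $x$, and that the exponent below is larger than $1$.

\begin{proposition}\label{prop:euler}
For every $0<r\le1$ there is a function $\mathcal E\ge0$ with $\int\mathcal E\le Cr^{3/2}$ such that, for every $x\in X$, some $b_x\in\mathscr V$ satisfies
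\[
|b_x|\le C\min\{\dist_x,r\},\qquad|\nabla b_x-\Id|\le CE_x,\qquad E_x\doteq\mathcal E+\one_{X\setminus B_r(x)}.
\]
\end{proposition}

\begin{proof}
Let $\{x_k\}$ be a maximal $r$-separated set. The balls $\hat B_k\doteq B_{4r}(x_k)$ have bounded overlap. We call $k$ \emph{regular} if $B_r(x_k)$ contains a point that is good for an index $a(k)$ with $r_{a(k)}\ge5r$. In this case $\hat B_k\subset2B_{a(k)}$.

If $k$ is not regular, then $B_r(x_k)$ is covered, up to a null set, by balls $B_a$ with $r_a<5r$. By \eqref{eq:pack} the corresponding balls $\hat B_k$ have total volume at most $Cr^{3/2}$. For these $k$ we set $\mathcal E_k=\one_{\hat B_k}$, and $b_x=0$ for $x\in B_r(x_k)$.

\textbf{Step 1.} Fix $a$, write $u=u_a$, and put $A_{ijl}\doteq\Hess u_i(\nabla u_j,\nabla u_l)$. We claim that
\begin{equation}\label{eq:osc}
\sum_{k:\,a(k)=a}\int_{\hat B_k}|A-A_{\hat B_k}|\le Cr^{1/2}r_a^{n-3/2}.
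\end{equation}
By scaling we may take $r_a=1$. We have
\[
2A_{ijl}=\nabla G_{il}\cdot\nabla u_j+\nabla G_{ij}\cdot\nabla u_l-\nabla G_{jl}\cdot\nabla u_i .
\]
By polarization it is enough to prove \eqref{eq:osc} for $\nabla g\cdot\nabla u_j$ in place of $A$, where $g=|\nabla(\xi\cdot u)|^2$ and $|\xi|\le2$.

Testing \eqref{eq:bochner} with a cut-off function gives $|\bDelta g|(3B_a)\le C$. Multiplying $g$ by another cut-off function we get $\tilde g$, equal to $g$ on $2B_a$, with $\|\nabla\tilde g\|_2+|\bDelta\tilde g|(X)\le C$. Let $g_t=P_t\tilde g$ for $0<t\le1$. Since $\tilde g-g_t=-\int_0^tP_s\bDelta\tilde g\di s$, the bounds \eqref{eq:heat} give $\|\nabla(\tilde g-g_t)\|_1\le C\sqrt t$. Moreover $\|\nabla g_t\|_2\le C$ and $\|\Hess g_t\|_2\le Ct^{-1/2}$, so that
\[
\int_{2B_a}|\nabla(\nabla g_t\cdot\nabla u_j)|\le Ct^{-1/2}.
\]
By the Poincar\'e inequality the sum in question is at most $C(\sqrt t+rt^{-1/2})$. The choice $t=r$ proves the claim.

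\textbf{Step 2.} Let $k$ be regular. Write $B=\hat B_k$ and $u=u_{a(k)}-u_{a(k)}(x_k)$. By \eqref{eq:good1}, $|G_B-I|\le C\delta^{1/4}$. Summing over repeated indices, we define
\[
c_{ijl}\doteq(A_B)_{ij'l'}(G_B^{-1})_{j'j}(G_B^{-1})_{l'l},\qquad\tilde u_i\doteq u_i-\tfrac12c_{ijl}u_ju_l .
\]
Then $r|c|\le Cr\fint_B|\Hess u|\le C\delta^{1/4}$. Hence, on $B$, the Gram matrix of $\tilde u$ differs from $G$ by at most $C\delta^{1/4}$. Furthermore
\[
\Hess\tilde u_i=T_i-c_{ijl}u_j\Hess u_l,\qquad T_i\doteq\Hess u_i-c_{ijl}\,\mathrm du_j\otimes\mathrm du_l .
\]
Where $|G-G_B|\le1/4$, the gradients $\nabla u_j$ form a uniformly nondegenerate frame. Evaluating $T_i$ on it gives $|T_i|\le C(|A-A_B|+|c||G-G_B|)$. Elsewhere we have $|T_i|\le C(|\Hess u|+|c|)|G-G_B|$. Since $\|G-G_B\|_{L^2(B)}\le Cr\|\Hess u\|_{L^2(B)}$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:corrected}
\int_B|\Hess\tilde u|\le C\int_B|A-A_B|+Cr\int_B|\Hess u|^2 .
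\end{equation}

After composing $\tilde u$ with a linear map close to the identity, we may assume that its Gram matrix $\tilde G$ has mean $I$ on $B$. We set
\[
\mathcal E_k\doteq\left(|\tilde G-I|+r|\Hess\tilde u|\right)\one_B,\qquad b_x\doteq\chi_x\sum_i\left(\tilde u_i-\tilde u_i(x)\right)\nabla\tilde u_i\quad\text{for }x\in B_r(x_k).
\]
Here $\chi_x$ is $1/r$-Lipschitz, equal to $1$ on $B_r(x)$ and to $0$ outside $B_{2r}(x)$. On $B_r(x)$ we have
\[
\nabla b_x=\sum_i\mathrm d\tilde u_i\otimes\mathrm d\tilde u_i+\sum_i(\tilde u_i-\tilde u_i(x))\Hess\tilde u_i .
\]
So the pointwise bounds in the statement hold with $\mathcal E=\sum_k\mathcal E_k$.

By the Poincar\'e inequality, $\int\mathcal E_k\le Cr\int_B|\Hess\tilde u|$. By \eqref{eq:osc} and \eqref{eq:corrected}, the indices with $a(k)=a$ contribute to $\int\mathcal E$ at most
\[
Cr^{3/2}r_a^{n-3/2}+Cr^2r_a^{n-2}\le Cr^{3/2}r_a^{n-3/2}.
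\]
We conclude by \eqref{eq:pack}.
\end{proof}

The next lemma expresses the approximate scale invariance of the heat kernel. It holds in every dilated space $X_\lambda$ as well, with $b_x$, $r$ and $E_x$ transported there.

\begin{lemma}\label{lem:heatdil}
Let $g$ be Lipschitz with bounded Laplacian and let $0<t\le1$. Then
\[
\left|\int p_t(x,\cdot)\,b_x\cdot\nabla g-2t\int p_t(x,\cdot)\,\Delta g\right|\le C\left(\|\nabla g\|_\infty+\sqrt t\,\|\Delta g\|_\infty\right)\Theta_t(x),
\]
where $\Theta_t(x)\doteq\int_0^ts^{-1/2}\int E_x\,q_s(x,\cdot)\di\meas\di s$. Moreover
\begin{equation}\label{eq:theta}
\int\Theta_t\le C\sqrt t\left(\int\mathcal E+\meas(X)e^{-r^2/Ct}\right).
\end{equation}
\end{lemma}

\begin{proof}
Write $p_s=p_s(x,\cdot)$, $g_s=P_{t-s}g$ and $F(s)=\int p_s\,b_x\cdot\nabla g_s$. Since $|b_x|\le C\dist_x$, we have $F(0^+)=0$. Integrating by parts and using \eqref{eq:rellich2},
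\begin{align*}
F'(s)&=\int\left(\Delta p_s\,b_x\cdot\nabla g_s+\Delta g_s\,b_x\cdot\nabla p_s+\dv b_x\,p_s\Delta g_s\right)\\
&=2\int p_s\Delta g_s+O\left(\int E_x\left(|\nabla p_s||\nabla g_s|+p_s|\Delta g_s|\right)\right).
\end{align*}
The integral $\int p_s\Delta g_s=\int p_t\Delta g$ does not depend on $s$. The first assertion follows from \eqref{eq:heat}, and the second from Fubini's theorem.
\end{proof}

\begin{corollary}\label{cor:heattrace}
On $X$ we have $|Z(t)-(4\pi t)^{-n/2}\meas(X)|\le Ct^{(1-n)/2}$ for $0<t\le1$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:heatdil} with $g=p_t(x,\cdot)$ and $r=t^{1/3}$. We have
\[
\int g\,b_x\cdot\nabla g=-\frac12\int g^2\dv b_x=-\frac n2p_{2t}(x,x)+O\left(t^{-n/2}\int E_x\,q_t(x,\cdot)\right).
\]
Integrating in $x$ we obtain $|2tZ'(2t)+\frac n2Z(2t)|\le Ct^{(1-n)/2}$. Hence $|(t^{n/2}Z)'|\le Ct^{-1/2}$, and we conclude by \eqref{eq:leading}.
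\end{proof}

\subsubsection{The damped resolvent}

We now fix $\lambda\ge2$ and \emph{work in the dilated space} $X_\lambda$ until the end of the paper, keeping the same notation. Thus $\meas(X)\le C\lambda^n$, the bound \eqref{eq:pack} reads $\sum r_a^{n-3/2}\le C\lambda^{n-3/2}$, and our goal is to count the eigenvalues of $H$ in $[0,1]$.

We write $\langle f\rangle(y)\doteq\fint_{B_1(y)}f$ and we define
\[
W_0\doteq\sup_a\left(r_a^{-1}+|\Hess u_a|\right)\one_{5B_a},\qquad W(y)\doteq\sup_{s\ge1}\fint_{B_s(y)}W_0,\qquad V\doteq\min\{W,1\}.
\]
By doubling, $W(y)\le CW(z)$ when $\dist(y,z)\le1$, so $\langle V\rangle\le CV$. By the maximal inequality,
\[
\int W^{3/2}\le C\int W_0^{3/2}\le C\sum_ar_a^{n-3/2}\le C\lambda^{n-3/2}.
\]

Let $1/\lambda\le w\le1$. We say that a Borel function $U:X\to[0,1]$ is \emph{admissible} if
\[
V\le w+U\qquad\text{and}\qquad\langle U\rangle\le C(w+U).
\]
The main example is $U_w\doteq V\one_{\{V>w\}}$. Setting $\sigma\doteq(w\lambda)^{-1}\le1$, it satisfies
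\begin{equation}\label{eq:intU}
\int U_w\le w^{-1/2}\int W^{3/2}\le C\lambda^{n-1}\sigma^{1/2}.
\end{equation}

For admissible $U$ and $\zeta\in\mathcal Z_w\doteq\{|\zeta-1|\le3w,\ \im\zeta\ge w/2\}$ we consider
\[
R\doteq(H-\zeta-iU)^{-1},\qquad R_0\doteq(H-\zeta)^{-1}.
\]
The operator $R$ is symmetric for the bilinear pairing $\int fg$. Taking imaginary parts we get
\begin{equation}\label{eq:dissip}
\int(\im\zeta+U)|Rf|^2\le\left|\int f\,\overline{Rf}\right| .
\end{equation}
In particular $\|R\|,\|R_0\|\le2/w$. Let $\tau\doteq10^{-3}$ and $P\doteq P_\tau$. Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
R=e^{\tau\zeta}PR+J(1+iUR),\qquad J\doteq\int_0^\tau e^{s\zeta}P_s\di s,
\end{equation}
and $J$ has norm at most $1/600$ on $L^2$ and on $L^\infty$.

For $x\in X$ we set
\[
\phi_x\doteq p_\tau(x,\cdot),\qquad\psi_x\doteq R\phi_x,\qquad\en_x\doteq|\psi_x|^2+|\nabla\psi_x|^2,\qquad\gamma_x\doteq e^{-\dist_x}.
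\]
Note that $\phi_x\le C\gamma_x^2$ and $\int\gamma_x^{1/2}\le C$. By \eqref{eq:local} and Fubini's theorem,
\begin{equation}\label{eq:average}
\int f\,\en_x\le C\int\langle f\rangle\left(|\psi_x|^2+\gamma_x\right)\qquad\text{for every }f\ge0.
\end{equation}

The following lemma is the main analytic estimate. We defer its proof to Subsection~\ref{sub:morawetz}.

\begin{lemma}[Pointwise resolvent bound]\label{lem:morawetz}
If $U$ is admissible and $\zeta\in\mathcal Z_w$, then
\[
\int(\gamma_x+w+U)|\psi_x|^2\le C\qquad\text{for every }x\in X.
\]
\end{lemma}

\begin{lemma}\label{lem:conseq}
Under the same assumptions the following hold.
\begin{enumerate}
\item[(a)] $\|\en_x\|_\infty+\int e^{cw\dist_x}\en_x\le C/w$ for every $x$.
\item[(b)] $\int\left(\int f\,\en_x\right)\di\meas(x)\le Cw^{-1}\int f$ for every $f\ge0$.
\item[(c)] Let $S\ge0$ be a function with $U\le S^2\le\im\zeta+U$. Then $SRS=T'+T''$, where $\operatorname{rank}T'\le C\int S^2$ and $\|T''\|\le1/50$.
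\item[(d)] The trace norm of $P(R-R_0)P$ is at most $Cw^{-1}\int U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Lemma~\ref{lem:morawetz} gives $\|\psi_x\|_2^2\le C/w$, so the $L^\infty$ bound follows from \eqref{eq:local}. Let $\theta=e^{\kappa w\dist_x}$ with $0<\kappa\le1/2$. We test the equation of $\psi_x$ with $\theta\overline{\psi_x}$ and take imaginary parts. Using \eqref{eq:average} and Lemma~\ref{lem:morawetz},
\[
\frac w2\int\theta|\psi_x|^2\le\kappa w\int\theta\,\en_x+C\int\gamma_x|\psi_x|\le C\kappa w\int\theta|\psi_x|^2+C.
\]
We choose $\kappa$ small and apply \eqref{eq:average} once more.

(b) Let $g\in L^2$ and $\psi=RPg$. By symmetry $P\psi(y)=\int\psi_y\,Pg$, so $\|P\psi\|_\infty\le Cw^{-1/2}\|g\|_2$. By \eqref{eq:duhamel},
\[
\psi=(1-iJU)^{-1}\left(e^{\tau\zeta}P\psi+JPg\right),
\]
whence $\|\psi\|_\infty\le Cw^{-1/2}\|g\|_2$. The kernel of $RP$ is $\psi_x(y)$. Therefore $\int|\psi_x(y)|^2\di\meas(x)\le C/w$ for a.e. $y$, and we conclude by integrating \eqref{eq:average} in $x$.

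(c) We have $U\le S\le2$, and \eqref{eq:dissip} gives $\|SRS\|\le1$. By \eqref{eq:duhamel},
\[
SRS=e^{\tau\zeta}SPRS+SJ(S+iURS),
\]
and the last term has norm at most $6\|J\|\le1/100$. The operator $SPRS$ is the transpose of $SRPS$. Its squared Hilbert--Schmidt norm is
\[
\int S^2(x)\left(\int S^2|\psi_x|^2\right)\di\meas(x)\le C\int S^2,
\]
by Lemma~\ref{lem:morawetz}. So at most $C\int S^2$ singular values of $e^{\tau\zeta}SPRS$ exceed $1/100$.

(d) Take $S=U^{1/2}$ in (c). The resolvent identity reads $R-R_0=iR_0S\,SR$, and it implies $RS=R_0S(1+iT'+iT'')$. Thus $R_0S=(RS-iR_0ST')(1+iT'')^{-1}$ and
\[
P(R-R_0)P=L+L',\qquad L\doteq iPRS(1+iT'')^{-1}SRP,\qquad\operatorname{rank}L'\le C\int U.
\]
By (b), the squared Hilbert--Schmidt norms of $SRP$ and of its transpose $PRS$ are at most $Cw^{-1}\int U$. Hence the trace norm of $L$ satisfies the same bound. The first $\operatorname{rank}L'$ singular values of $P(R-R_0)P$ are at most $4/w$. The remaining ones are bounded by those of $L$, by Weyl's inequality.
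\end{proof}

\subsubsection{The differential equation and conclusion}

Let $\nu$ be the counting measure of the eigenvalues of $H$ on $X_\lambda$, and let $\beta\doteq2\tau$. For a positive measure $\mu$ on $[0,\infty)$ we put
\[
Z_\mu(s)\doteq\int e^{-sh}\di\mu(h),\qquad\Phi_\mu(\zeta)\doteq\int\frac{e^{-\beta h}}{h-\zeta}\di\mu(h).
\]
Thus $\Phi_\nu=\tr(PR_0P)$. We also define the differential operator
\[
\mathcal L\Phi\doteq\zeta\Phi'+\left(1-\frac n2+\beta\zeta\right)\Phi .
\]
Let $\Gamma$ be the polygonal path with consecutive vertices $1+i/\lambda$, $1+i$, $-1+i$, $-1-i$, $1-i$, $1-i/\lambda$. We denote by $\Gamma^+$ the union of its first two sides.

\begin{proposition}\label{prop:ode}
For $\zeta\in\Gamma^+$ and $w=\im\zeta$,
\[
\left|\mathcal L\Phi_\nu(\zeta)+\beta Z_\nu(\beta)\right|\le C\lambda^{n-1}w^{-2}(w\lambda)^{-1/8}.
\]
\end{proposition}

\begin{proof}
Take $U=U_w$, and recall that $\sigma=(w\lambda)^{-1}$. We apply Proposition~\ref{prop:euler} at the scale $\sigma^{3/4}$ of the original space. In $X_\lambda$ this gives
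\[
r=\lambda\sigma^{3/4}=w^{-1}\sigma^{-1/4}\ge1,\qquad\int\mathcal E\le C\lambda^n\sigma^{9/8}.
\]

Fix $x$ and drop it from $\psi_x$, $\phi_x$, $b_x$. Then $-\Delta\psi=\zeta\psi+iU\psi+\phi$. We write $\approx$ for equality up to an error bounded by a constant times
\[
\mathcal F(x)\doteq\int(E_x+rU)\en_x+\int U\phi_x^2+w^{-1/2}\Theta_\tau(x).
\]
Integrating by parts and using the equation,
\[
2\int\Delta\psi\,b\cdot\nabla\psi\approx n\zeta\int\psi^2-2\int\phi\,b\cdot\nabla\psi,\qquad\int\nabla\psi\cdot\nabla\psi\approx\zeta\int\psi^2+\int\phi\psi .
\]
By Lemma~\ref{lem:conseq}(a), both $\nabla\psi$ and $\Delta\psi$ are bounded by $Cw^{-1/2}$. So Lemma~\ref{lem:heatdil} gives
\[
\int\phi\,b\cdot\nabla\psi\approx\beta\int\phi\,\Delta\psi\approx-\beta\zeta\int\phi\psi-\beta\int\phi^2 .
\]
Inserting these three relations in \eqref{eq:rellich2} with $f=g=\psi$, we obtain
\[
\zeta\int\psi^2+\left(1-\frac n2+\beta\zeta\right)\int\phi\psi+\beta\int\phi^2\approx0 .
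\]

We now integrate in $x$. Let $\Phi^U\doteq\tr(PRP)$, regarded as a function of $\zeta$ with $U$ fixed. The three integrals become $\tr(PR^2P)=(\Phi^U)'$, $\Phi^U$ and $Z_\nu(\beta)$. By Lemma~\ref{lem:conseq}(a),(b), by \eqref{eq:theta} and by \eqref{eq:intU},
\[
\left|\mathcal L\Phi^U(\zeta)+\beta Z_\nu(\beta)\right|\le C\int\mathcal F\le\frac Cw\left(\int\mathcal E+\lambda^ne^{-cwr}+r\int U\right)\le C\lambda^{n-1}w^{-2}\sigma^{1/8}.
\]
In the last inequality we used $wr=\sigma^{-1/4}$ and $\lambda\sigma=1/w$.

Finally, the disc with centre $\zeta$ and radius $w/2$ is contained in $\mathcal Z_w$. On this disc $|\Phi^U-\Phi_\nu|\le Cw^{-1}\int U$, by Lemma~\ref{lem:conseq}(d). Cauchy's estimate and \eqref{eq:intU} give $|\mathcal L(\Phi^U-\Phi_\nu)(\zeta)|\le C\lambda^{n-1}w^{-2}\sigma^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The range $1\le\lambda\le2$ follows from the case $\lambda=2$, so let $\lambda\ge2$. Define $\nu_0$ by $\nu_0([0,h])=c_n\meas(X)h^{n/2}$, where $\meas$ is the measure of $X_\lambda$. We have to prove that
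\[
|\nu([0,1])-\nu_0([0,1])|\le C\lambda^{n-1}.
\]

\textbf{Step 1.} We estimate $\Psi\doteq\Phi_\nu-\Phi_{\nu_0}$ on $\Gamma$. Since $Z_{\nu_0}(s)=(4\pi s)^{-n/2}\meas(X)$, Corollary~\ref{cor:heattrace} gives
\begin{equation}\label{eq:Zdiff}
|Z_\nu(s)-Z_{\nu_0}(s)|\le C\lambda^{n-1}\qquad\text{for all }s\ge\beta.
\end{equation}
For $s\ge\lambda^2$ this holds because both terms are bounded by $C$. If $\re\zeta=-1$, then
\[
\Psi(\zeta)=\int_0^\infty e^{s\zeta}(Z_\nu-Z_{\nu_0})(\beta+s)\di s,
\]
so $|\Psi|\le C\lambda^{n-1}$ on the left side of $\Gamma$.

The function $F(h)=e^{-\beta h}/(h-\zeta)$ satisfies $\int(h\,\partial_hF+\frac n2F)\di\nu_0=0$, by an integration by parts. This identity is the same as $\mathcal L\Phi_{\nu_0}+\beta Z_{\nu_0}(\beta)=0$. By Proposition~\ref{prop:ode} and \eqref{eq:Zdiff},
\[
|\mathcal L\Psi|\le C\lambda^{n-1}\left(1+w^{-2}(w\lambda)^{-1/8}\right)\qquad\text{on }\Gamma^+ .
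\]
On $\Gamma^+$ we have $1\le|\zeta|\le\sqrt2$. Integrating this linear differential equation from $-1+i$, we find $|\Psi|\le C\lambda^{n-1}$ on the top side of $\Gamma$, and
\[
|\Psi(1+iw)|\le C\lambda^{n-1}\left(1+w^{-1}(w\lambda)^{-1/8}\right)\qquad\text{for }1/\lambda\le w\le1 .
\]
Since $\Psi(\bar\zeta)=\overline{\Psi(\zeta)}$ and $|\Phi_{\nu_0}(1+i/\lambda)|\le C\lambda^n$, it follows that
\begin{equation}\label{eq:Psi}
\int_\Gamma|\Psi|\,|\mathrm d\zeta|\le C\lambda^{n-1},\qquad|\Phi_\nu(1+i/\lambda)|+|\Phi_{\nu_0}(1+i/\lambda)|\le C\lambda^n .
\end{equation}

\textbf{Step 2.} We apply Pleijel's argument. Let $\eps=1/\lambda$, $h\ge0$ and $y=1-h$. Closing $\Gamma$ with a vertical segment, we get for $h\ne1$
\[
\frac1{2\pi i}\int_\Gamma\frac{e^{\beta(\zeta-h)}}{\zeta-h}\di\zeta=\one_{[0,1]}(h)-\frac{e^{\beta y}}\pi\arctan\frac\eps y+O(\eps e^{\beta y}).
\]
Now $\arctan(\eps/y)=\eps y/(y^2+\eps^2)+O\left(\eps^2/(y^2+\eps^2)\right)$, and after this substitution the formula holds for $h=1$ too. Up to sign and to the factor $\eps$, these two fractions are the real and imaginary parts of $(h-1-i\eps)^{-1}$. Integrating against $\mu=\nu$ or $\mu=\nu_0$, we obtain
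\[
\left|\mu([0,1])+\frac1{2\pi i}\int_\Gamma e^{\beta\zeta}\Phi_\mu(\zeta)\di\zeta\right|\le C\eps\left(|\Phi_\mu(1+i\eps)|+Z_\mu(\beta)\right)\le C\lambda^{n-1}.
\]
We subtract the two inequalities and conclude by \eqref{eq:Psi}.
\end{proof}

\subsubsection{Proof of the pointwise resolvent bound}\label{sub:morawetz}

\begin{proof}[Proof of Lemma \ref{lem:morawetz}]
We drop the index $x$ and set $\mathcal A\doteq\int\gamma|\psi|^2$ and $\mathcal R\doteq1+\mathcal A^{1/2}$. By \eqref{eq:dissip},
\begin{equation}\label{eq:D}
\int(w+U)|\psi|^2\le2\int\phi|\psi|\le C\mathcal R .
\end{equation}
It is therefore enough to prove that $\mathcal A\le C\mathcal R$.

Suppose first that no point of $B_1(x)$ is good for an index $a$ with $r_a\ge2$. Then $W_0\ge1/2$ a.e. on $B_1(x)$. Hence $w+U\ge V\ge c(1+\dist_x)^{-n}\ge c\gamma$, and \eqref{eq:D} concludes.

We may thus assume that some $x'\in B_1(x)$ is good for an index $a$ with $\rho\doteq r_a\ge2$. We write $d=\dist_{x'}$ and $u=u_a-u_a(x')$.

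\textbf{Step 1.} We identify the terms controlled by the damping. By \eqref{eq:average} and \eqref{eq:D}, every $f\ge0$ with $\langle f\rangle\le C(w+U)$ satisfies $\int f\en\le C\mathcal R$. This applies to $w+U$, because $U$ is admissible. It also applies to
\[
f_0\doteq\left(\rho^{-1}+|\Hess u|\right)\one_{B_\rho(x')}.
\]
Indeed $\langle f_0\rangle\le W$ by definition, while $\langle f_0\rangle\le C$ by \eqref{eq:bochner} and the bound on $\nabla u$. So $\langle f_0\rangle\le CV$.

We write the equation as $-\Delta\psi=\psi+F$, with $|F|\le(3w+U)|\psi|+\phi$. By \eqref{eq:average} we also have $\int\phi\,\en^{1/2}\le C(\int\gamma\en)^{1/2}\le C\mathcal R$. Therefore
\begin{equation}\label{eq:errors}
\int f_0\en+\int|F|\,\en^{1/2}\le C\mathcal R .
\end{equation}
Testing the equation with $\theta\bar\psi$, for a real $\theta\in W^{1,2}$ with $|\theta|\le C$, we deduce
\begin{equation}\label{eq:equip}
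\left|\int\theta\left(|\nabla\psi|^2-|\psi|^2\right)\right|\le\int|\nabla\theta|\,\en+C\mathcal R .
\end{equation}

\textbf{Step 2.} We apply a convex multiplier. On $\R^n$ let $\varphi_1(y)=(1+|y|^2)^{1/2}-(1+|y|^2)^{1/4}$. A direct computation shows that
\[
|D\varphi_1|+|D^2\varphi_1|\le C,\qquad D^2\varphi_1\ge c(1+|y|)^{-3/2}I,\qquad|D^3\varphi_1|\le C(1+|y|)^{-2}.
\]
For $\ell\ge1$, to be chosen, let $\varphi(y)=\ell\varphi_1(y/\ell)$ and $\alpha\doteq\ell^{-1}(1+d/\ell)^{-3/2}$. On $B_\rho(x')$ we have $d/2\le|u|\le Cd$, by \eqref{eq:good2}. Hence, with constants independent of $\ell$,
\[
D^2\varphi(u)\ge c\alpha I,\qquad|D^3\varphi(u)|\le C\alpha/\ell .
\]

Let $\chi$ be $2/\rho$-Lipschitz, equal to $1$ on $B_{\rho/2}(x')$ and to $0$ outside $B_\rho(x')$. Take $b=\chi\nabla(\varphi\circ u)\in\mathscr V$. Identity \eqref{eq:rellich}, with $f=\psi$ and $g=\bar\psi$, becomes
\[
2\int\nabla^sb(\nabla\psi,\nabla\bar\psi)=\int\dv b\left(|\nabla\psi|^2-|\psi|^2\right)+2\re\int F\,b\cdot\nabla\bar\psi .
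\]
On the left,
\[
\nabla^sb(\nabla\psi,\nabla\bar\psi)\ge c\chi\alpha\sum_i|\nabla u_i\cdot\nabla\psi|^2-Cf_0\en .
\]
On the right, since $u$ is harmonic, $\dv b=\theta+O(f_0)$ with $\theta=\chi\sum_{ij}G_{ij}\partial_{ij}\varphi(u)$. Moreover $|\nabla\theta|\le C\chi\alpha/\ell+Cf_0$. Thus \eqref{eq:errors} and \eqref{eq:equip} give
\[
\int\chi\alpha\sum_i|\nabla u_i\cdot\nabla\psi|^2\le\frac C\ell\int\chi\alpha\,\en+C\mathcal R .
\]
Applying \eqref{eq:equip} with $\theta=\chi\alpha$, we also get
\[
\int\chi\alpha|\psi|^2\le\int\chi\alpha|\nabla\psi|^2+\frac C\ell\int\chi\alpha\,\en+C\mathcal R .
\]
Finally $|\nabla\psi|^2\le\sum_i|\nabla u_i\cdot\nabla\psi|^2+|G-I||\nabla\psi|^2$. We combine these three inequalities and fix $\ell$ large, independently of $\delta$. The result is
\begin{equation}\label{eq:almost}
\int\chi\alpha\,\en\le C\int\chi\alpha|G-I|\,\en+C\mathcal R .
\end{equation}

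\textbf{Step 3.} It remains to handle the degeneration of $G$. Let $z\in B_{\rho+1}(x')$ and $s=1+d(z)$. Then $B_s(z)\subset B_{1+2d(z)}(x')$ and $1+2d(z)\le4\rho$. So \eqref{eq:good1} gives $|G_{B_s(z)}-I|\le C\delta^{1/4}$. Applying the Poincar\'e inequality at the dyadic radii between $1$ and $s$, we get
\[
\langle|G-I|\rangle(z)\le C\delta^{1/4}+C(1+d(z))W(z).
\]
The left hand side is also bounded by $C$, and $\alpha(1+d)\le1$. Moreover $\alpha\le\chi\alpha+2/\rho\le\chi\alpha+2V$ on $B_{\rho+1}(x')$. Hence
\[
\langle\chi\alpha|G-I|\rangle\le C\delta^{1/4}\chi\alpha+CV\qquad\text{on }X.
\]
By \eqref{eq:average} and \eqref{eq:D}, the integral on the right of \eqref{eq:almost} is at most $C\delta^{1/4}\int\chi\alpha|\psi|^2+C\mathcal R$. For small $\delta$ we obtain $\int\chi\alpha\,\en\le C\mathcal R$.

On $B_{\rho/2}(x')$ we have $\gamma\le C\chi\alpha$. Outside this ball, the definition of $W$ gives $V\ge cd^{-n}\ge c\gamma$. Together with \eqref{eq:D}, this proves $\mathcal A\le C\mathcal R$.
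\end{proof}

\subsection{Convex domains}\label{sub:convex}

\begin{proof}[Proof of Corollary \ref{cor:convex}]
Let $X$ be the double of $\overline\Omega$ along its boundary. It is a nonnegatively curved Alexandrov space without boundary, so it satisfies our assumptions. The even and odd parts of $W^{1,2}(X)$ are copies of $H^1(\Omega)$ and $H^1_0(\Omega)$. By Theorem~\ref{thm:main},
\[
N^{\rm Neu}(\lambda)+N^{\rm Dir}(\lambda)=2c_n|\Omega|\lambda^n+O(\lambda^{n-1}).
\]
Since $N^{\rm Dir}\le N^{\rm Neu}$, it is enough to prove that $N^{\rm Neu}(\lambda)\le N^{\rm Dir}(\lambda)+C\lambda^{n-1}$ for $\lambda\ge2$.

We work in $X_\lambda$. Let $d$ be the distance from $\partial\Omega$ and let $\Lambda=\{d\le2\}$. By convexity $\meas(\{d\le s\})\le Cs\lambda^{n-1}$. Consider the quadratic forms
\[
Q_0(f)=\int\left(|\nabla f|^2-|f|^2\right),\qquad Q_1(f)=Q_0(f)-3\int_\Lambda|f|^2 .
\]
We write $\iota(Q)$ for the largest dimension of a subspace on which $Q\le0$.

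\textbf{Step 1.} Choose even functions $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_1|^2+|\nabla\chi_2|^2\le3\,\one_\Lambda$, such that $\chi_1=0$ on $\{d\le1\}$ and $\chi_2=0$ outside $\Lambda$. Then $Q_0(f)\ge Q_1(\chi_1f)+Q_1(\chi_2f)$.

If $f$ is supported in $\Lambda$ and $Q_1(f)\le0$, Jensen's inequality gives $\int\bar fP_1f\ge e^{-4}\|f\|_2^2$. A space of such functions has dimension at most $e^4\int_\Lambda p_1(x,x)\le C\lambda^{n-1}$. If $f$ is even, then $\chi_1f$ restricted to one copy of $\Omega$ belongs to $H^1_0$. Hence
\[
N^{\rm Neu}(\lambda)\le\iota(Q_1|_{\rm odd})+C\lambda^{n-1}\le N^{\rm Dir}(\lambda)+\iota(Q_1)-\iota(Q_0)+C\lambda^{n-1}.
\]
In the second inequality we used that $\iota(Q_1|_{\rm even})\ge\iota(Q_0|_{\rm even})$.

\textbf{Step 2.} Let $w=1/\lambda$, $\zeta=1+iw$, $U=\max\{U_w,e^{-d}\}$ and $S^2=w+U$. Then $U$ is admissible, $\int S^2\le C\lambda^{n-1}$ and $3\,\one_\Lambda\le25S^2$. Therefore $\iota(Q_1)-\iota(Q_0)$ is at most the number of eigenvalues in $(0,25]$ of the self-adjoint operator $\mathcal B=S^{-1}(H-1)S^{-1}$.

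Since $(\mathcal B-i)^{-1}=SRS$, each of these eigenvalues gives a singular value of $SRS$ larger than $1/26$. By Lemma~\ref{lem:conseq}(c), there are at most $C\lambda^{n-1}$ of them.
\end{proof}

\end{document}
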